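\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1. #2.} }

\title[Approximation of planar $W^{2,q}$ homeomorphisms]{Diffeomorphic approximation of planar Sobolev $W^{2,q}$ homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every planar homeomorphism of class $W^{2,q}$, $1\le q<\infty$, is a limit in the $W^{2,q}$ norm of smooth diffeomorphisms with the same image. No set is removed from the domain and nothing is assumed about the Jacobian. The main tool is a diffeomorphic extension of a Jordan curve to the disc with a linear bound for the second derivatives.
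\end{abstract}

\maketitle

\section{Introduction}

In nonlinear elasticity a deformation of a body $\Omega\subset\R^n$ is a Sobolev map, and it should be injective because matter does not interpenetrate. Both in regularity theory and in computations one would like to replace such a map by a nearby smooth map that is still injective. Convolution does not achieve this. Whether it can be done at all is the Ball--Evans approximation problem \cite{B}.

For first derivatives the planar problem was solved by Iwaniec, Kovalev and Onninen \cite{IKO} in $W^{1,p}$, $1<p<\infty$, and by Hencl and Pratelli \cite{HP} in $W^{1,1}$. There are counterexamples for $n\ge4$ and small $p$ \cite{HV,CHT}, and a positive answer for $n=3$ has been announced in \cite{O}.

Much less is known in the setting of the second gradient energies
$$
\int_\Omega\bigl(W(Df)+\delta_0|D^2f|^q\bigr),
$$
which go back to Toupin \cite{T}. Campbell and Hencl \cite{CH} considered planar $W^{2,1}$ homeomorphisms with $J_f>0$ a.e. They approximated them in $W^{2,1}$ outside a locally finite union of squares of small total measure. D'Onofrio \cite{D} studied the smoothing of piecewise quadratic $C^1$ homeomorphisms with Jacobian bounded away from zero, and obtained a conditional global result. The approximation of general $W^{2,q}$ homeomorphisms is Open problem 6 in the survey \cite{H}. We solve it in the plane for every finite $q\ge1$.

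Our first result is a second order counterpart of the extension theorem of \cite{HP}. The need for such a statement was pointed out in \cite{CH}. Its constant does not depend on the shape of the curve or on a lower bound for the speed. By $\D$ we denote the unit disc.

\begin{thm}\label{ext}
Let $1\le q<\infty$, let $\gamma:\partial\D\to\R^2$ be a $C^\infty$ embedding and let $P$ be the domain that it bounds. There is a homeomorphism $G:\overline\D\to\overline P$ of class $C^1(\overline\D)\cap W^{2,q}(\D)$, which is a $C^\infty$ diffeomorphism in $\D$, such that $G=\gamma$ and $\partial_rG=0$ on $\partial\D$ and
$$
\|DG\|_{W^{1,q}(\D)}\le C(q)\,\|\gamma''\|_{L^q(\partial\D)}.
$$
\end{thm}

The second result is the approximation theorem.

\begin{thm}\label{main}
Let $1\le q<\infty$, let $\Omega\subset\R^2$ be a domain and let $f\in W^{2,q}_{\rm loc}(\Omega,\R^2)$ be a homeomorphism onto its image. For every $\nu>0$ there is a $C^\infty$ diffeomorphism $g$ of $\Omega$ onto $f(\Omega)$ such that $g-f\in W^{2,q}_0(\Omega,\R^2)$ and
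$$
\|g-f\|_{W^{2,q}(\Omega)}+\|g-f\|_{L^\infty(\Omega)}<\nu .
$$
\end{thm}

The range of $q$ is optimal, since a $W^{2,\infty}$ limit of smooth maps is of class $C^2$. We do not estimate $g^{-1}$ or negative powers of $J_g$, so the convergence of energies that blow up under compression is not addressed.

Theorem \ref{ext} rests on the fact that a segment of length $l$ can be traversed from rest to rest in time $\sqrt l$ with bounded acceleration. We triangulate $P$ so that the square roots of the sizes of the triangles have a bounded sum. Then we shrink the curve across one triangle at a time. For Theorem \ref{main} we cover $\Omega$ by small squares. On good squares $f$ is close to a map of rank one or two and we smooth it by explicit formulas. On bad squares the first derivative is controlled by the second one and we use Theorem \ref{ext}.

The division into good and bad squares with an extension theorem on the bad ones comes from \cite{HP}, the comparison with quadratic polynomials from \cite{CH}, and local replacement in finitely many rounds from \cite{IKO}. Quadtrees were used to build triangulations of small total length by Eppstein \cite{E}. The planar counting argument in Section \ref{sec:tri} is that of Chiba and Nishizeki \cite{CN}, and the layout in Section \ref{sec:ext} is a weighted relative of visibility representations of planar graphs \cite{TT}.

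\section{Preliminaries}

The exponent $q$ is fixed, and $C,c$ are positive constants that depend only on $q$. Smooth means $C^\infty$. We write $B_r=B(0,r)$, $\T=\R/\mathbb Z$, $u\wedge v=\det(u,v)$, and $u^\perp$ for the anticlockwise rotation of $u$ by a right angle. A planar map is \emph{regular} at a point if it is smooth near that point and has positive Jacobian there. On a disc $W^{2,q}$ embeds into $C^0\cap W^{1,2q}$, also for $q=1$. Hence it is an algebra, and composition from the left with a smooth map is continuous on it.

We fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. We put $\chi(t)=3t^2-2t^3$ for $t\in[0,1]$. Then
\begin{equation}\label{chi}
(\chi')^2\le36\min\{\chi,1-\chi\}.
\end{equation}
For a real function $w\in C^{1,1}(I)$ and a Borel function $0\le h\in L^1(\R)$, integration by parts against a primitive of $h$ gives
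\begin{equation}\label{parts}
\int_Ih(w)|w'|^2\le\|h\|_{L^1}\Bigl(2\sup_I|w'|+\int_I|w''|\Bigr).
\end{equation}
See \cite{ST} for estimates of this kind. We use two classical facts of plane topology.
\begin{itemize}
\item[(T1)] A triangulated closed disc with more than one triangle contains a triangle that meets the boundary in exactly one edge or exactly two edges. Its removal leaves a triangulated disc \cite[Chapter 3]{Mo}.
\item[(T2)] A diffeomorphism between neighbourhoods of two smooth Jordan curves that takes the curve to the curve and the inner side to the inner side agrees near the curve with a diffeomorphism of the enclosed closed discs \cite[Chapters 8 and 9]{Hi}.
\end{itemize}

\subsection{Fine approximation}\label{fine}
A map $F$ on an open set $O$ is \emph{finely approximated} by maps of some class if for every positive continuous $\omega$ the class contains a map $G$ with
$$
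\int_O\omega\sum_{k=0}^2|D^k(G-F)|^q<1.
$$
A suitable $\omega$ forces $G-F\in W^{2,q}_0(O)$ and forces $|G-F|$ below any given positive continuous function.

If $F:O\to O'$ is proper and $|G-F|<\frac12\min\{1,\dist(F,\partial O')\}$, then $G$ is properly homotopic to $F$ as a map into $O'$. If moreover the degree is one and $G$ is a sense-preserving local homeomorphism, then $G$ is a homeomorphism onto $O'$.

\subsection{Removing degenerate points}
A fibre $F^{-1}(y)$ of a $C^1$ map is \emph{simple} if it contains no Jordan curve and there is a unit vector $e$ with $\nabla\langle F,e\rangle\ne0$ on it.

\begin{lemma}\label{soft}
Let $F:O\to O'$ be a proper map of class $C^1\cap W^{2,q}_{\rm loc}$ between planar open sets, with $J_F\ge0$ and with simple fibres. Then $F$ is finely approximated by everywhere regular maps $G$. We may require that $|DG-DF|$ lies below a given positive continuous function, and that $G=F$ outside a given neighbourhood of the set where $F$ is not regular.

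In particular, a homeomorphism of class $C^1\cap W^{2,q}_{\rm loc}$ with $DF\neq0$ everywhere is finely approximated by diffeomorphisms with the same image.
\end{lemma}

\begin{proof}
By properness there are a locally finite family of open sets $V_j\Subset O'$, compact sets $K_j\subset V_j$ covering $O'$, and unit vectors $e_j$ with $\nabla\langle F,e_j\rangle\ne0$ on $F^{-1}(\overline V_j)$. We construct $F_0=F$ and $F_j=F_{j-1}+\eps_j\psi_je_j^\perp$, where $\psi_j\in C^1\cap W^{2,q}$ has compact support in $U_j=F^{-1}(V_j)$. With $N_j=\{J_{F_j}=0\}$ we require
\begin{equation}\label{induct}
J_{F_j}\ge0,\qquad N_j\subset N_{j-1}\setminus F^{-1}(K_j),\qquad F_j=F\text{ on }N_j .
\end{equation}
The numbers $\eps_j>0$ can be as small as we wish, so we may assume that $u=\langle F_{j-1},e_j\rangle$ has no critical point in $U_j$.

Let $z\in N_{j-1}\cap F^{-1}(K_j)$ and follow the level curve of $u$ through $z$. As long as it stays in $N_{j-1}$, the map $F_{j-1}=F$ is constant on it. The fibre of $F$ is a compact subset of $U_j$ without Jordan curves, so the curve leaves $N_{j-1}$ in both directions. Thus $z$ is an interior point of a compact level arc with endpoints outside $N_{j-1}$. Choose a smooth $w$ with $\nabla u\wedge\nabla w>0$ on this arc. Then $(u,w)$ are $C^1$ coordinates near the arc. In a thin coordinate rectangle around it put $\psi=\alpha(u)\beta(w)$. Here $\alpha\ge0$ and $\beta$ are smooth with compact supports, $\alpha(u(z))>0$, and $\beta'>0$ except near the two ends of the rectangle, where $J_{F_{j-1}}>0$.

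The function $\nabla u\wedge\nabla\psi$ is nonnegative outside a compact subset of $\{J_{F_{j-1}}>0\}$. It is positive at $z$ and at every point of $N_{j-1}$ where $\psi\ne0$. Let $\psi_j$ be a finite sum of such functions with $\nabla u\wedge\nabla\psi_j>0$ on $N_{j-1}\cap F^{-1}(K_j)$. Since
$$
J_{F_j}=J_{F_{j-1}}+\eps_j\nabla u\wedge\nabla\psi_j,
$$
we get \eqref{induct} for small $\eps_j$.

The sequence $F_j$ is locally eventually constant. Its limit is of class $C^1\cap W^{2,q}_{\rm loc}$ and has positive Jacobian. Mollification with a partition of unity gives $G$. To keep $F$ outside the given neighbourhood, interpolate between $G$ and $F$ by a cutoff function that varies only where $F$ is regular. The last assertion follows from Section \ref{fine}, after a reflection if necessary.
\end{proof}

\begin{lemma}\label{points}
Let $P$ be a smooth Jordan domain. Let $G\in C^1(\overline\D)\cap W^{2,q}(\D)$ satisfy $J_G\ge0$, map $\D$ into $P$, and map $\partial\D$ homeomorphically onto $\partial P$ with positive orientation. Let $Y\subset P$ be finite. Assume that the fibres over $P\setminus Y$ are simple and that for some $K$
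\begin{equation}\label{gl}
|DG|^2\le K|G-y|\quad\text{for all }y\in Y.
\end{equation}
Then $G$ is a $W^{2,q}$ limit of maps in $C^1(\overline\D)$ that are diffeomorphisms of $\D$ onto $P$ and have the same values and derivative as $G$ on $\partial\D$.
\end{lemma}

\begin{proof}
For small $r$ put $\Phi(z)=y+\zeta(|z-y|/r)(z-y)$ in the discs $B(y,2r)$, $y\in Y$, and $\Phi(z)=z$ elsewhere. On $\{0<|G-y|<2r\}$ we have
$$
|D^2(\Phi\circ G)|\le C|DG|^2/r+C|D^2G|\le CK+C|D^2G| .
$$
The measure of this set tends to zero with $r$. Hence $\Phi\circ G\to G$ in $W^{2,q}$, and it suffices to approximate $\Phi\circ G$ for fixed $r$.

Apply Lemma \ref{soft} in $\D\setminus G^{-1}(Y)$ and extend the result by $G$. We get $G_1\in C^1(\overline\D)$, as close to $G$ in $W^{2,q}$ as we wish and with the same boundary data. It maps $\D\setminus G^{-1}(Y)$ diffeomorphically onto $P\setminus Y$. Each set $G_1^{-1}(B(y,r))$ is open and relatively compact in $\D$, and its boundary lies in the smooth Jordan curve $G_1^{-1}(\partial B(y,r))$. So it is the disc bounded by this curve. By (T2) we can change $G_1$ in these discs to a diffeomorphism $G_2:\D\to P$. The maps $((1-t)\Phi+t\,{\rm id})\circ G_2$, $0<t<1$, are diffeomorphisms. As $t\to0$ they converge in $W^{2,q}$ to $\Phi\circ G_2=\Phi\circ G_1$.
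\end{proof}

\subsection{Curves}
Let $\gamma$ be a smooth immersion of a compact interval or of $\T$ with $\int|\gamma''|/|\gamma'|\ge\frac1{100}$. This always holds on $\T$. Divide the domain into \emph{basic intervals} $I_i$ with
$$
\tfrac1{200}\le\int_{I_i}\frac{|\gamma''|}{|\gamma'|}\le\tfrac1{100},
$$
and put $M_i=\max_{I_i}|\gamma'|$. On $I_i$ we have $|\gamma'|\ge M_i/2$, and the tangent turns by at most $\frac1{100}$. Moreover,
\begin{equation}\label{basic}
M_i\le C\int_{I_i}|\gamma''|,\qquad M_i^q|I_i|^{1-q}\le C\int_{I_i}|\gamma''|^q .
\end{equation}
We say that a curve \emph{stops} at a parameter where its derivative vanishes.

\begin{lemma}\label{arcs}
Let $\gamma\in W^{2,q}([0,1],\R^2)$ be injective and a smooth immersion near both endpoints. Let $V\supset\gamma((0,1))$ be open. There is a smooth embedding $\tilde\gamma$, equal to $\gamma$ near the endpoints, with $\tilde\gamma((0,1))\subset V$ and $\|\tilde\gamma'\|_{W^{1,q}}\le C\|\gamma'\|_{W^{1,q}}$.
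\end{lemma}

\begin{proof}
Approximate $\gamma$ in $W^{2,q}$ by a generic smooth curve $\gamma_1$ that equals $\gamma$ near the endpoints. It is an immersion with finitely many self-intersections, all transversal. For a close approximation $\gamma_1((0,1))\subset V$, and self-intersections occur only at parameters close to $Z=\{\gamma'=0\}$. If $Z$ is empty, we are done. Otherwise $\int|\gamma''|/|\gamma'|$ diverges as we approach $Z$ from either endpoint. Hence $\gamma_1$ has a division into basic intervals, and the first and last of them contain no parameter of a self-intersection.

The image of $\gamma_1$ is a finite graph. Consider paths in it from $\gamma(0)$ to $\gamma(1)$, written as concatenations of arcs $\gamma_1(J)$ with each $J$ inside a basic interval. Take one with the fewest arcs, and among these a shortest one. It is simple, it uses each basic interval at most once, and it uses the first and the last in full. Round its corners by curves of length $O(\delta)$ and curvature $O(1/\delta)$, where $\delta$ is small. We get a smooth embedded arc, which we parametrize as follows.

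Run through the first and last arc on their original intervals, keeping $\gamma_1$ near the outer end and stopping at the inner end. Run through any other arc $\gamma_1(J)$, $J\subset I_i$, in time $|I_i|/2$, using $\chi$ to stop at both ends. In each case the parametrization is $\gamma_1\circ w$ with $w$ monotone, $|w'|\le C$ and $|w''|\le C/|I_i|$. By \eqref{basic} its second derivative has $q$-th power integral at most $C\int_{I_i}|\gamma_1''|^q$. The remaining time is used for the rounded corners, again with stops, or for waiting at a stop. The corners contribute $o(1)$ as $\delta\to0$.

The result has the form $\Gamma\circ w$, where $\Gamma$ is the arclength parametrization of the smooth arc and $w\in C^{1,1}$ is nondecreasing. Finally approximate $w$ in $W^{2,q}$ by a smooth function with positive derivative that equals $w$ near the endpoints.
\end{proof}

\section{Triangulation of a Jordan domain}\label{sec:tri}

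Let $\Delta=\{0\le y\le x\le1\}$. A \emph{chart} is a sense-preserving diffeomorphism $L$ defined on $\Delta$ or on $[0,1]^2$ and smooth up to the boundary. It has \emph{weight} $t>0$ if
\begin{equation}\label{weight}
|DL|\le t^2,\qquad|D^2L(z)[\xi,\xi]|\le t^2|\xi|^2+\varphi(\ell(z))\,|D\ell\,\xi|^2
\end{equation}
for some real affine function $\ell$ with $|D\ell|\le2$ and some Borel $\varphi\ge0$ with $\|\varphi\|_{L^q(\R)}\le t^2$.

\begin{lemma}\label{tri}
Let $\gamma:\T\to\R^2$ be a smooth embedding with $\|\gamma''\|_{L^q}\le2$ and basic intervals $I_i$, and let $P$ be the domain that it bounds. Then $\overline P$ has a finite simplicial triangulation by curved triangles $T=L_T(\Delta)$ with the following properties.
\begin{itemize}
\item[(i)] $L_T$ is a chart of weight $t_T$, and $\sum_Tt_T\le C$.
\item[(ii)] On a common edge two charts differ by an affine change of parameter.
\item[(iii)] The endpoints of the arcs $\gamma(I_i)$ are vertices. Along a side of $\Delta$ that $L_T$ maps into $\partial P$, the derivative of $\gamma^{-1}\circ L_T$ is at most $Ct_T$ in absolute value.
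\end{itemize}
\end{lemma}

\begin{proof}
\step{1}{Monotone arcs}
Let $m_i$ be the number of points of $I_i$ where $\gamma'$ is parallel to a coordinate axis. By the area formula for the tangent angle, the mean of $m_i$ over all rotations of the axes is at most $C$. Since $\sum M_i\le C$ by \eqref{basic}, we can choose axes with $\sum M_i(m_i+1)\le C$. \emph{Mark} these points of $\partial P$ and the endpoints of all $\gamma(I_i)$. The marked points divide $\partial P$ into arcs that are strictly monotone in both coordinates. Their lengths $l_j$ satisfy
$$
\sum_j\sqrt{l_j}\le\sum_i\sqrt{(m_i+1)M_i|I_i|}\le C .
$$

\step{2}{Subdivision by squares}
For $k\ge-4$ let $\mathcal G_k$ be the union of the lines of the dyadic grid of mesh $2^{-k}$. Translate all these grids by one vector, uniformly distributed in $[0,16]^2$. Let $n_k$ be the number of arcs that meet $\mathcal G_k$. Its mean is at most $\sum_j\min\{1,2^{k+1}l_j\}$, so the mean of $\sum_k2^{-k/2}n_k$ is at most $C\sum\sqrt{l_j}$. As $\diam P\le1$, we can fix a translation such that $\overline P$ misses $\mathcal G_{-4}$, no marked point lies on a grid line, no grid vertex lies on $\partial P$, and
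\begin{equation}\label{nk}
\sum_k2^{-k/2}n_k\le C .
\end{equation}

A \emph{piece} of generation $k$ is a component $W$ of $P\setminus\mathcal G_k$. It is a Jordan domain in an open grid square $Q$. Call it \emph{active} if $\overline W$ contains a marked point. The endpoints of an arc that misses $\mathcal G_k$ belong to the closure of the same piece. Hence at most $1+n_k$ pieces of generation $k$ are active.

The set $\partial W\cap Q$ is a union of components of $\partial P\cap Q$. A component without marked points is monotone, so it separates $W$ from a corner of $Q$. Different components cut off disjoint parts of $Q$. Thus at most four components have no marked point.

Start with $P$ and replace every active piece by the pieces of the next generation that it contains. A piece $W$ has at most $C(1+n)$ such children, where $n$ is the number of points of $\partial P\cap\partial W$ on the two midlines of $Q$. A monotone arc meets these lines at most twice. So $n$ is at most $8$ plus twice the number of arcs that meet $\mathcal G_{k+1}$ and have an endpoint in $\overline W$. Summing over active $W$, we create at most $C(1+n_k+n_{k+1})$ pieces of generation $k+1$.

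Stop at a generation in which each square contains at most one marked point. By \eqref{nk} the final pieces satisfy
\begin{equation}\label{pieces}
\sum_W\sqrt{\diam W}\le C .
\end{equation}
Count the marked point, if there is one, as a corner. Then each final piece has at most $15$ smooth sides and all its angles lie in $(0,\pi]$. Along each side the tangent turns by at most $\frac1{100}$.

\step{3}{Cells}
For a final piece $W$ choose a direction that makes an angle at least $\frac1{100}$ with all tangents of all its sides, and call it vertical. Cut $W$ along the vertical lines through its corners. We get at most $C$ regions which, in suitable Cartesian coordinates, have the form
$$
\{0\le u\le a,\ h_-(u)\le v\le h_+(u)\},\qquad h_\pm\text{ smooth},\quad|h_\pm'|\le C .
$$
If the graphs meet at an end, they do so at a nonzero angle, and we cut off a very short tip by a further vertical line. The resulting quadrilaterals and tips are the \emph{cells}. A quadrilateral has the chart
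$$
L(x,y)=\bigl(ax,(1-y)h_-(ax)+yh_+(ax)\bigr),\qquad(x,y)\in[0,1]^2 .
$$
A tip of width $\eps$ at $u=0$ has the chart
$$
L(x,y)=\Bigl(\eps x,\ h_-(\eps x)+y\,\frac{(h_+-h_-)(\eps x)}x\Bigr),\qquad(x,y)\in\Delta,
$$
whose first and second derivatives are $O(\eps)$. A side of a cell either lies in $\partial P$ or is a segment with relative interior in $P$. We call the latter sides \emph{inner}. The charts are affine on them.

For a quadrilateral take $\ell=x$ and $\varphi(x)=a^2(|h_-''|+|h_+''|)(ax)$ on $[0,1]$. The other terms in \eqref{weight} are bounded by $C\diam W$. If the graph of $h_\pm$ is $\gamma(J)$ with $J\subset I_i$, then $a\approx M_i|J|$ and $|h_\pm''|\le C|\gamma''|/M_i^2$. Hence
$$
\|a^2h_\pm''(a\,\cdot)\|_{L^q(0,1)}^{1/2}\le C\Bigl(|J|^{2q-1}\int_J|\gamma''|^q\Bigr)^{1/(2q)}\le C\Bigl(|J|+\int_J|\gamma''|^q\Bigr).
$$
Thus the chart of a cell $K\subset\overline W$ has weight
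$$
t_K=C\sqrt{\diam W}+C\sum_{\gamma(J)\text{ side of }K}\Bigl(|J|+\int_J|\gamma''|^q\Bigr),
$$
also for tips if they are short enough. By \eqref{pieces}, $\sum_Kt_K\le C$. Along a side $\gamma(J)$ the derivative of $\gamma^{-1}\circ L$ is at most $C|J|\le Ct_K$.

Take as vertices all corners of cells and one interior point of each side that lies in $\partial P$. They divide the inner sides into edges $e$. We claim that
\begin{equation}\label{edges}
\sum_e\sqrt{|e|}\le C .
\end{equation}
Each such edge separates two cells and is no longer than the diameter of either. Two cells share at most $16$ edges. The cells with $\sqrt{\diam K}>t$ form a planar adjacency graph, which has at most three times as many edges as vertices. Therefore $\#\{e:\sqrt{|e|}>t\}\le48\,\#\{K:\sqrt{\diam K}>t\}$. Integration in $t$ gives \eqref{edges}.

\step{4}{Triangles}
Fix a cell with chart $L$. Let $p_j$ be the preimages of the vertices on its boundary, in cyclic order. Choose points $p_j'$ in the interior of the domain of $L$, very close to $p_j$, that are the vertices of a strictly convex polygon and make each $p_jp_{j+1}p_{j+1}'p_j'$ a strictly convex quadrilateral. To do so, first shrink by a homothety and then bend the sides slightly outwards. Split each of these quadrilaterals into two triangles. In the inner polygon join the points corresponding to consecutive corners, and split the central part if it is a quadrilateral.

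For each side there remains a convex polygon bounded by a chain $p_0',\dots,p_n'$ and its chord. It is a single triangle for a side in $\partial P$. For an inner side let $d_1,\dots,d_n$ be the lengths of the corresponding edges in the image, and $d=\sum d_j$. If $n\ge2$, take an edge containing the midpoint of the side, say the $j$-th. Cut the polygon $p_0'p_{j-1}'p_j'p_n'$ into at most two triangles and assign the size $d$ to them. Continue in the same way with the two remaining chains. Their lengths $d',d''$ are at most $d/2$, so
$$
5\sqrt{d'}+5\sqrt{d''}+8\sqrt{d_j}\ge\frac{7(d'+d''+d_j)}{\sqrt d}=7\sqrt d .
$$
By induction the square roots of all assigned sizes add up to at most $8\sum\sqrt{d_j}-5\sqrt d$. Assign the size $|e|$ to the two thin triangles along an inner edge $e$.

The chart of each triangle is $L$ composed with an affine map. It has weight $Ct_K$. We use this weight for the at most $C$ triangles of the cell that have no assigned size, among them those with an edge in $\partial P$. Now consider a triangle of size $d$. As $p_j'\to p_j$, its chart converges in $C^2$ to an affine map onto a segment of length at most $d$. So it has weight $C\sqrt d$ if the $p_j'$ are close enough. Together with \eqref{edges} this gives (i), and (ii) and (iii) hold by construction. No two edges have the same endpoints, because each edge is straight or has an endpoint that belongs to one cell only. Hence the triangulation is simplicial.
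\end{proof}

\section{Shrinking the curve and proof of Theorem \ref{ext}}\label{sec:ext}

\begin{proof}[Proof of Theorem \ref{ext}]
Denote the given curve by $\gamma^*:\T\to\R^2$ and its domain by $P^*$. We may assume that it is positively oriented and that $\|(\gamma^*)''\|_{L^q}=1$. Let $n$ be its inner unit normal. Choose $\eps>0$ such that $(\theta,t)\mapsto\gamma^*(\theta)+tn(\theta)$ is an embedding for $0\le t\le\eps$, and
$$
\eps\|n\|_{C^2}\le1,\qquad\eps|n'|\le\tfrac12|(\gamma^*)'| .
$$
Apply Lemma \ref{tri} to $\gamma=\gamma^*+\eps n$ and its domain $P$.

We define $G$ on $\T\times[0,6]$, identified with an annulus by $(\theta,s)\mapsto(1-s/12)e^{2\pi i\theta}$, and let it be constant on the remaining disc. It will be piecewise smooth and of class $C^1$. At the end we correct it by Lemma \ref{points}.

\step{1}{Parameters of the vertices}
By (T1) there are triangulated discs $\overline P=P_0\supset P_1\supset\dots\supset P_m$, where $P_k$ arises from $P_{k-1}$ by removing a triangle $T_k$, and $P_m$ is one triangle. At each step a boundary edge $ab$ is replaced by a path $avb$, or conversely. In the first case $v$ has not been on any earlier boundary. We can therefore place all vertices at distinct points $\theta_v\in\T$ so that the vertices of each $\partial P_k$ appear in their cyclic order: a new vertex is put at any unused point between its two neighbours.

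Let $w_v=\sum_{T\ni v}t_T$, so that $\sum w_v\le C$. Keeping the cyclic order, move the points $\theta_v$ to the centres of consecutive intervals of lengths $w_v/\sum_{v'} w_{v'}$. Then
\begin{equation}\label{gap}
\dist(\theta_v,\theta_{v'})\ge ct_T\quad\text{if }v\in T\text{ and }v'\ne v .
\end{equation}
Parametrize $\partial P_k$ by a homeomorphism $\gamma_k$ as follows. For an edge $ab$ of $\partial P_k$ and a triangle $T$ containing it, put
$$
\gamma_k(\theta)=L_T\Bigl(L_T^{-1}a+\chi\Bigl(\frac{\theta-\theta_a}{\theta_b-\theta_a}\Bigr)(L_T^{-1}b-L_T^{-1}a)\Bigr),\qquad\theta_a\le\theta\le\theta_b .
$$
By Lemma \ref{tri}\,(ii) this does not depend on $T$.

\step{2}{Crossing the triangles}
Divide $[4,5]$ into consecutive intervals of lengths proportional to $t_{T_1},\dots,t_{T_m}$. On the $k$-th interval let $\tau\in[0,1]$ be the affinely rescaled variable $s$. Put $G=\gamma_k(\theta)$ on the edges common to $\partial P_{k-1}$ and $\partial P_k$. On the remaining parameter interval put
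$$
G=L_{T_k}\circ R,\qquad R=(1-\chi(\tau))L_{T_k}^{-1}\gamma_{k-1}(\theta)+\chi(\tau)L_{T_k}^{-1}\gamma_k(\theta).
$$
Here $R$ interpolates between one side of $\Delta$ and the other two along disjoint chords. So it maps the open rectangle bijectively onto the interior of $\Delta$, and $R_s\ne0$ there. The triangle lies to the left of the old path and to the right of the new one, whence $R_\theta\wedge R_s\ge0$. For $5\le s\le6$ put $G=L_{P_m}\circ R$ with
$$
R=o+(1-\chi(s-5))\bigl(L_{P_m}^{-1}\gamma_m(\theta)-o\bigr),
$$
where $o$ is the barycentre of $\Delta$. The pieces fit together in $C^1$ because $\chi'(0)=\chi'(1)=0$.

We have tiled $\T\times[4,6]$ by rectangles on which $G=L_T\circ R$ for some $T$. By \eqref{gap}, with $t=t_T$,
$$
|DR|\le C/t,\qquad|D^2R|\le C/t^2 .
$$
The horizontal side of such a rectangle has length at least $ct$. So has the vertical side, unless $R$ is independent of $s$. Put $w=\ell\circ R$. Then \eqref{weight} gives $|DG|\le C$ and $|D^2G|\le C+C\varphi(w)|\nabla w|^2$. On a horizontal or vertical segment of length $l\ge ct$, inequality \eqref{parts} gives
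$$
\int\varphi(w)^q|w'|^{2q}\le Ct^{2-2q}\,t^{2q}\,(t^{-1}+lt^{-2})\le Cl .
$$
Thus the integral of $|D^2G|^q$ over each rectangle is at most $C$ times its area. Consequently
\begin{equation}\label{sweep}
\int_{\T\times[4,6]}|D^2G|^q\le C,\qquad\int_\T|\gamma_0''|^q\le C .
\end{equation}

\step{3}{Changing the parametrization}
Write $I_i=[a_i,a_{i+1}]$ and $\gamma_0=\gamma\circ\phi_3$, where $\phi_3$ is an increasing lift with $|\phi_3(\theta)-\theta|\le2$. Let $b_i=\phi_3^{-1}(a_i)$. Lemma \ref{tri}\,(iii) and \eqref{gap} give $0\le\phi_3'\le C$, so $b_{i+1}-b_i\ge c|I_i|$. We connect the identity to $\phi_3$ by increasing functions $\phi(\cdot,s)$, $0\le s\le4$.

For $1\le s\le2$ put $a_i(s)=(1-\chi(s-1))a_i+\chi(s-1)b_i$ and $l_i(s)=a_{i+1}(s)-a_i(s)\ge c|I_i|$, and define
$$
\phi(\theta,s)=a_i+|I_i|\,\chi\Bigl(\frac{\theta-a_i(s)}{l_i(s)}\Bigr),\qquad a_i(s)\le\theta\le a_{i+1}(s).
$$
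Let $\phi_1=\phi(\cdot,1)$ and $\phi_2=\phi(\cdot,2)$, and put
$$
\phi=\begin{cases}(1-\chi(s))\theta+\chi(s)\phi_1,&0\le s\le1,\\
(1-\chi(s-2))\phi_2+\chi(s-2)\phi_3,&2\le s\le3,\\
\phi_3,&3\le s\le4.\end{cases}
$$
Then $\phi\in C^{1,1}$ and $|D\phi|\le C$. In each of the four bands every level set of $\phi$ is the graph of a monotone function of $s$, so its length is at most $C$. The coarea formula yields
\begin{equation}\label{co}
\int_{\T\times[0,4]}|\gamma''(\phi)|^q|D\phi|^{2q}\le C .
\end{equation}
Where $\phi\in I_i$, we have $|D^2\phi|\le C/|I_i|$ for $s\le1$ and $|D^2\phi|\le C|I_i|/l_i(s)^2$ for $1\le s\le2$. For $s\ge2$ we have $|D^2\phi|\le C(1+|\phi_2''|+|\phi_3''|)$, and
$$
M_i|\phi_3''|\le2|\gamma_0''|+2|\gamma''(\phi_3)|(\phi_3')^2 .
$$
By \eqref{basic}, \eqref{sweep} and \eqref{co} it follows that
\begin{equation}\label{co2}
\int_{\T\times[0,4]}|\gamma'(\phi)|^q|D^2\phi|^q\le C+C\sum_iM_i^q|I_i|^{1-q}\le C .
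\end{equation}
For $0\le s\le4$ define
$$
G=\gamma^*(\phi)+\eps\chi(s/4)\,n(\phi).
$$
Then $G=\gamma^*$ at $s=0$, $G=\gamma_0$ at $s=4$, and $G_s=0$ on both circles. By the choice of $\eps$, we have $|DG|\le C$ and
$$
|D^2G|\le C\bigl(1+|\gamma''(\phi)||D\phi|^2+|\gamma'(\phi)||D^2\phi|\bigr).
$$
Estimates \eqref{sweep}, \eqref{co} and \eqref{co2} now give $\|DG\|_{W^{1,q}(\D)}\le C$. The band $0<s<4$ is mapped bijectively onto $P^*\setminus\overline P$, with $J_G\ge0$ and $G_s\ne0$.

\step{4}{The fibres}
Let $Y$ consist of the vertices and the point $L_{P_m}(o)$. Let $y\in P^*\setminus Y$. If $y$ lies on no edge, its fibre is one point, at which $G_s\ne0$. If $y$ lies on an open edge, this edge belongs to $\partial P_k$ for a set of consecutive $k$. The fibre is then a point or a vertical segment, on which $G_\theta$ is a fixed nonzero vector. So the fibres over $P^*\setminus Y$ are simple.

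It suffices to check \eqref{gl} on each of the finitely many rectangles, and $K$ need not be controlled. In the rectangles of Step 2 each barycentric coordinate $\lambda$ of $R$ is a sum, with positive coefficients, of products of factors $\chi$ and $1-\chi$ with affine arguments. By \eqref{chi}, $|\nabla\lambda|^2\le K\lambda$. If $y$ is a vertex of $T$, then $|G-y|$ is comparable to the sum of the coordinates of the other two vertices, and \eqref{gl} follows. Near the fibre of $L_{P_m}(o)$ it follows directly from \eqref{chi}.

For $s\le3$ the map stays away from $Y$. For $3\le s\le4$ and a vertex $y\in\partial P$, the quantity $|G-y|$ is comparable to $|\gamma_0-y|+1-\chi(s/4)$, while $|DG|\le C(|\gamma_0'|+\chi'(s/4))$. So \eqref{gl} holds there too. Lemma \ref{points} completes the proof.
\end{proof}

\section{Local replacement near maps of rank one or two}

In this section $\sigma\in(0,\frac1{10})$ is fixed and constants may depend on it. In Section \ref{sec:main} it will be an absolute constant. A \emph{model} is a smooth map $m:\overline B_6\to\R^2$ that, after a rotation of the domain and a rigid motion of the target, has one of the following forms.
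\begin{itemize}
\item[(I)] $\|m-A\|_{C^2}\le b/4$, where $A(x,y)=(ax,\pm by)$ and $a\ge b\ge0$.
\item[(II)] $m=a\,(p,\pi(p))$, where $a\ge0$, $\|p-x\|_{C^2}\le\sigma/100$, and $\pi$ is a polynomial of degree at most two with coefficients in $[-1,1]$.
\end{itemize}
Every affine map is a model.

\begin{lemma}\label{replace}
Let $F\in W^{2,q}(B_6,\R^2)$ be a sense-preserving homeomorphism, let $m$ be a model and let $\eta=\|F-m\|_{W^{2,q}(B_6)}$. At least one of the following holds.
\begin{itemize}
\item[(a)] $\|DF\|_{W^{1,q}(B_6)}\le C\eta$.
\item[(b)] There is a homeomorphism $\tilde F$, equal to $F$ outside a compact subset of $B_6$, with $\|\tilde F-F\|_{W^{2,q}(B_6)}\le C\eta$. It is regular on $B_1$ and at every $z\in B_6$ such that $F$ is regular on $B(z,\sigma)\cap B_6$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\eta=0$, then $F$ is a model of type (I) with $b>0$, and (b) holds with $\tilde F=F$. Let $\eta>0$. For (b) it suffices to find a homeomorphism with the stated estimate that equals $F$ outside a compact subset of $B_{11/2}$ and is $C^1$ with nonzero derivative near the required points. Indeed, let $O$ consist of its regular points and of those points of $B_{11/2}$ near which it is $C^1$ with nonzero derivative. We then apply Lemma \ref{soft} in $O$, changing the map only in $B_{11/2}$.

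\step{1}{Rank two}
Suppose that $m$ has type (I) and $\eta\le\delta b$, where $\delta$ is a small constant. Write $w=F-m$ in polar coordinates. For some $r_0\in(2,3)$ the traces $w_0=w(r_0,\cdot)$ and $w_1=\partial_rw(r_0,\cdot)$ satisfy $\|w_0\|_{W^{2,q}}+\|w_1\|_{W^{1,q}}\le C\eta$. In $B_{r_0}$ replace $w$ by
$$
\zeta(r)\Bigl(w_0(\theta)+\int_\theta^{\theta+r-r_0}w_1\Bigr).
$$
This function has the same traces. It belongs to $C^1(\overline B_{r_0})$, and its $C^1$ and $W^{2,q}$ norms are at most $C\eta$. For small $\delta$ the derivative of the new map is within $b/2$ of $A$. So the new map is injective on $\overline B_{r_0}$ and maps it onto $F(\overline B_{r_0})$. It has all the required properties.

\step{2}{Reduction of the remaining cases}
If $m$ has type (I) and $\eta>\delta b$, replace $m$ by $(ax,0)$. The new value of $\eta$ is at most $C$ times the old one. So we may assume that $m$ has type (II). Let $\delta'$ be another small constant. If $\eta\ge\delta'a$, then (a) holds. Otherwise normalize $a=1$, so that $\eta<\delta'$. Put $\Xi=(p,y)$, $S(u,v)=(u,v-\pi(u))$ and $A_0(x,y)=(x,0)$. Then
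$$
f=S\circ F\circ\Xi^{-1}\quad\text{satisfies}\quad\|f-A_0\|_{W^{2,q}(B_5)}\le C\eta .
$$
We modify $f$ in a compact subset of $B_5$ and then transform back.

\step{3}{Flattening along a lens}
Let $d(x)=2-x^2/2$ and $\Lambda=\{|x|\le2,\ |y|\le d(x)\}$, so that $B_{3/2}\subset\Lambda\subset\overline B_2$. Fix a smooth $\psi$ with $|\psi-y|\le\sigma/4$ and $\psi=y$ outside a compact subset of $B_4$, such that $\psi_y\ge0$ vanishes exactly on $\partial\Lambda$. To obtain it, take a smooth $0\le\mu\le1$, equal to $1$ exactly on $\partial\Lambda$ and supported very near it, and a smooth $\beta\ge0$ of integral one supported in $(\frac52,3)$. Then prescribe $\psi_y=1-\mu+\beta(y)\int\mu(x,t)\,dt$.

Fix $\kappa\in C_c^\infty(B_5)$ with $\kappa=1$ on $B_4$. For $|t|<c$ the map $\Psi_t=(x,\psi+t\kappa)$ is a homeomorphism of $B_5$ that moves points by at most $\sigma/2$, and $A_0\circ\Psi_t=A_0$. It is uniformly bi-Lipschitz outside $B_4$. By Fubini's theorem, for $h\ge0$,
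$$
\int_{-c}^c\Bigl(\int_{B_5}h\circ\Psi_t+\int_{\partial\Lambda}h\circ\Psi_t\Bigr)dt\le C\int_{B_5}h .
$$
Apply this to the derivatives of $f-A_0$ and of $f-f_n$, where smooth $f_n$ converge rapidly to $f$ in $W^{2,q}$. We find $t$ such that $f_n\circ\Psi_t$ converges to $f_t=f\circ\Psi_t$ in $W^{2,q}$, both in $B_5$ and on the two arcs of $\partial\Lambda$, and
$$
\|f_t-A_0\|_{W^{2,q}(B_5)}+\sum_\pm\|\gamma_\pm-(x,0)\|_{W^{2,q}(-2,2)}\le C\eta .
$$
Here $\gamma_\pm(x)=f_t(x,\pm d(x))=(u_\pm(x),v_\pm(x))$. Two identities pass to the limit from $f_n\circ\Psi_t$. The trace of $\partial_yf_t$ on $\partial\Lambda$ is zero, and $\gamma_+'=\gamma_-'$ at $x=\pm2$.

\step{4}{Filling the lens}
For small $\delta'$ both $u_\pm$ map $[-2,2]$ onto the same interval $I$, with derivatives in $[\frac12,2]$. The functions $h_\pm=v_\pm\circ u_\pm^{-1}$ have $W^{2,q}$ norm at most $C\eta$. Their difference $k=h_+-h_-$ vanishes with its derivative at the ends of $I$. It has no other zero because $f_t$ is injective. In $\Lambda$ replace $f_t$ by $(U,V)$, where
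$$
\lambda=\chi\Bigl(\frac{y+d(x)}{2d(x)}\Bigr),\qquad U=u_-+\lambda(u_+-u_-),\qquad V=h_-(U)+\lambda k(U).
$$
Away from the tips, the map $(x,y)\mapsto(U,\lambda)$ is injective and $k(U)\ne0$. Hence $(U,V)$ is injective on $\Lambda$. It equals $f_t$ on $\partial\Lambda$, so it has the same image. Its $y$-derivative vanishes on the two arcs, so its derivative has the same trace as $Df_t$.

We have $|D^j\lambda|\le Cd^{-j}$ for $j=1,2$. For $w=u_+-u_-$, integration from the nearer tip gives
$$
\frac{|w|}d+|w'|\le C\int_{\{t:\ |t|\ge|x|\}}|w''(t)|\,dt\le C\eta\,d^{1-1/q}.
$$
The middle expression tends to zero at the tips. Since $\int_\Lambda d^{-1}=8$, we get $U\in C^1(\Lambda)$ and $\|U-x\|_{C^1}+\|U-x\|_{W^{2,q}}\le C\eta$. In particular $U_x\ge\frac12$, so that $\int_\Lambda|h_\pm''(U)|^q\le C\eta^q$. As $\dist(U,\partial I)\le Cd$, the expression $|k(U)|/d+|k'(U)|$ is also at most $C\eta d^{1-1/q}$ and tends to zero at the tips. Hence $V\in C^1(\Lambda)$ and $\|V\|_{W^{2,q}}\le C\eta$.

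The new map is a homeomorphism within $C\eta$ of $A_0$ in $W^{2,q}(B_5)$, and it is $C^1$ with nonzero derivative in $\Lambda$. If $f$ is regular at $\Psi_t(z)$, then $f_t$ is smooth near $z$ with nonzero derivative. The new map is then $C^1$ with nonzero derivative near $z$, also when $z\in\partial\Lambda$. Transforming back gives (b).
\end{proof}

\begin{lemma}\label{models}
Let $f\in W^{2,q}_{\rm loc}(\Omega,\R^2)$ and put
$$
E(z,r)=r^{-2}\inf_m\|f(z+r\,\cdot)-m\|_{W^{2,q}(B_6)},
$$
the infimum being over all models. Then $E(z,r)^q\le Cr^{-2}\int_{B(z,6r)}|D^2f|^q$, and for almost every $z_0$ we have $\sup_{|z-z_0|\le r}E(z,r)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
The first claim is the Poincar\'e inequality. For almost every $z_0$ the second order Taylor polynomial $T$ of $f$ satisfies
$$
\|(f-T)(z_0+r\,\cdot)\|_{W^{2,q}(B_7)}=o(r^2).
$$
If $Df(z_0)$ is invertible, then $T(z+r\,\cdot)$ is a model of type (I) for small $r$. At almost every point where $Df=0$ also $D^2f=0$, and we use a constant model.

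Let $Df(z_0)$ have rank one. We may assume that $z_0$ is a density point of $\{J_f=0\}$, which implies $\nabla J_T(z_0)=0$. After rigid motions $z_0=0$ and $T=a(x+T_1,T_2)$, where $a>0$ and $T_1,T_2$ are homogeneous quadratic polynomials. The linear part of $J_T$ is $a^2\partial_yT_2$, so $T_2=\beta x^2$ for some $\beta$. Put $X=x+T_1$. Then $T$ differs from $a(X,\beta X^2)$ by terms of degree at least three. Write $X(z+r\xi)=X(z)+rp(\xi)$, so that $p=\xi_1+O(r)$ in $C^2$. Up to a constant, $a(X,\beta X^2)$ becomes
$$
ar\bigl(p,\ 2\beta X(z)p+\beta rp^2\bigr),
$$
which is a model of type (II) for small $r$.
\end{proof}

\section{Good and bad squares -- Proof of Theorem \ref{main}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $f$ is sense-preserving. We show that it is finely approximated by diffeomorphisms onto $f(\Omega)$. Fix a positive continuous weight $\omega$ and a small $\eps>0$. We take $\omega$ so large that the degree argument of Section \ref{fine} applies.

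\step{1}{The squares}
Let $\rho$ be a positive $10^{-3}$-Lipschitz function with $\rho\le10^{-3}\min\{1,\dist(\cdot,\partial\Omega)\}$. Let $Q_j$ be the maximal closed dyadic squares in $\Omega$ whose side is at most $\min_{Q_j}\rho$. The side then lies between $\rho/3$ and $\rho$ at each point of $Q_j$. Let $z_j$ be the centre, $r_j$ twice the side, and $B^j=B(z_j,6r_j)$. If $B^i$ meets $B^j$, then $r_i\le4r_j$. The balls can be split into $N$ classes of pairwise disjoint balls, where $N$ is an absolute constant. Put $\sigma=1/(16N)$ and
$$
\E(w,U)=\int_U\omega\bigl(|D^2w|^q+\rho^{-q}|Dw|^q\bigr),\qquad[w]_U=\E(w,U)+\int_U\omega\rho^{-2q}|w|^q .
$$

Let $K\subset\Omega$ be compact. The sum of $r_j^2E(z_j,r_j)^q$ over the squares that meet $K$ tends to zero with $\max_K\rho$. Indeed, by Egorov's theorem the convergence in Lemma \ref{models} is uniform outside a set of small measure. Squares that are not contained in this set contribute $o(1)$. The others are handled by the first estimate of the lemma, the bounded overlap of the balls and the absolute continuity of $\int|D^2f|^q$.

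Using a locally finite cover of $\Omega$ by compact sets, we can thus choose $\rho$ so small that $\omega$ varies by at most a factor $2$ on each $B^j$ and
\begin{equation}\label{start}
\sum_j[f-m_j]_{B^j}\le\eps
\end{equation}
for some models $m_j$, rescaled to $B^j$.

\step{2}{The good squares}
Let $f_0=f$. For $k=1,\dots,N$ apply Lemma \ref{replace} to $f_{k-1}$ and $m_j$ on each ball of the $k$-th class. If (b) holds, make the replacement and call $Q_j$ \emph{good}. Otherwise do nothing and call $Q_j$ \emph{bad}. This defines a homeomorphism $f_k$ onto $f(\Omega)$ with
$$
[f_k-f_{k-1}]_\Omega\le C\sum_j[f_{k-1}-m_j]_{B^j}.
$$
By \eqref{start} and induction, the right-hand side is at most $C\eps$ in each round. Together with alternative (a) this gives
\begin{equation}\label{bad}
[f_N-f]_\Omega\le C\eps,\qquad\sum_{Q_j\text{ bad}}\E(f_N,B^j)\le C\eps .
\end{equation}
For a good square, the map is regular on $B(z_j,r_j)$ after its replacement. Each later round reduces this radius by at most $4\sigma r_j$. Hence $f_N$ is regular on $B(z_j,\frac34r_j)$, while $Q_j\subset B(z_j,\frac12r_j)$.

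\step{3}{Collapsing a neighbourhood of the grid}
A \emph{vertex} is now a corner of any square that lies on the boundary of a bad square. The vertices divide these boundaries into \emph{edges} $e$, whose lengths are comparable to $\rho$. Let $U$ be the union of the balls $B^j$ of the bad squares, and $U_0$ the union of the corresponding balls $B(z_j,r_j)$.

For an edge $e=[0,l]\times\{0\}$ let $\delta_e=10^{-4}l$. Take a cutoff function $\alpha$ at scale $l$, equal to $1$ on $[10\delta_e,l-10\delta_e]$ and supported in $[5\delta_e,l-5\delta_e]$. The maps
$$
(x,y)\mapsto\bigl(x,\ (1-\alpha(x))y+\alpha(x)\zeta(|y|/\delta_e)y\bigr)
$$
differ from the identity on disjoint sets. Apply all of them. Then apply, near each vertex $v$, the map
$$
z\mapsto v+\zeta\bigl(100|z-v|/\rho(v)\bigr)(z-v).
$$
The composition $\Psi$ is smooth and maps each square onto itself. It is the identity outside $U_0$, and $|D\Psi|+\rho|D^2\Psi|\le C$. In each bad square $Q$ it maps a collar of $\partial Q$ of width $c\diam Q$ into $\partial Q$. Replace $\zeta$ by $(1-t)\zeta+t$, with a separate small $t>0$ for each edge and vertex. This gives diffeomorphisms $\Psi'$ that preserve each square and are as close to $\Psi$ in $C^2$ as we wish, separately on each square.

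We next shift $f_N$ into general position. For $a\in B_c$ let
$$
\tau_a(z)=z+a\sum_{Q_j\text{ bad}}r_j\bigl(1-\zeta(|z-z_j|/r_j)\bigr).
$$
For small $c$ these are uniformly bi-Lipschitz diffeomorphisms with $\rho|D^2\tau_a|\le C$. They move points by at most $\rho/10$ and are the identity outside $U$. On $U_0$ the coefficient of $a$ is comparable to $\rho$. Therefore, for $z\in U_0$ and $h\ge0$,
$$
\int_{B_c}h(\tau_a(z))\,da\le C\rho(z)^{-2}\int_{B(z,\rho(z)/10)}h .
$$
For a map $F$ on an edge write
$$
\E(F,e)=\max_e\omega\cdot|e|\int_e\bigl(|F''|^q+|e|^{-q}|F'|^q\bigr),
$$
with derivatives taken along $e$. By Fubini's theorem and \eqref{bad} we can fix $a$ such that $F=f_N\circ\tau_a$ is of class $W^{2,q}$ on every edge and
\begin{equation}\label{grid}
\sum_{Q\text{ good}}\E(F\circ\Psi,Q\cap U)+\sum_e\E(F,e)\le C\eps .
\end{equation}
The homeomorphism $F$ is regular near every good square.

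\step{4}{Smoothing the grid}
Let $X$ be the union of the good squares and the edges. We construct a regular map $H$ on a neighbourhood of $X$ such that
\begin{itemize}
\item $H=F$ near the good squares and at all vertices;
\item $\E(H,e)\le C\E(F,e)$ for every edge;
\item $H|_{\partial Q}$ is a positively oriented Jordan curve for every bad $Q$.
\end{itemize}
Call an edge or a vertex \emph{free} if it is not contained in a good square. Around the image of each free vertex $v$ take a very small closed disc. For each edge $e$ at $v$, replace the part of $F(e)$ up to its last point in the disc by the radius to that point. The new arcs are disjoint apart from their endpoints, and the radii have the same cyclic order as the edges. Hence there is a fixed system of disjoint smooth arcs that leave the centre as segments parallel to the edges and then merge into these radii. Insert a copy of it scaled by a much smaller number $\delta_v$.

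The image of a free edge now has at most five parts. Run through them in comparable times, stopping at the junctions. Keep the parametrization $F$ near an end that is not free, and use $F(v)+\delta_v(z-v)$ near a free end $v$. The main part is $F\circ w$, with $w$ increasing and $|w'|+|e||w''|\le C$. The other parts contribute arbitrarily little if first the discs and then the numbers $\delta_v$ are small. So $\E(\cdot,e)$ grows by at most a constant factor.

The open arcs obtained in this way have pairwise disjoint simply connected neighbourhoods that avoid the rest of the image of $X$ and the points $F(z_j)$. Apply Lemma \ref{arcs} in these neighbourhoods. We get an injective map $H$ on $X$ with the required edge estimates. The winding number of $H|_{\partial Q_j}$ around $F(z_j)$ is still one.

Extend $H$ by $F$ near the good squares and by $F(v)+\delta_v(z-v)$ near each free vertex. Along a free edge $[0,l]\times\{0\}$ use $H(x,0)+y\,H_x(x,0)^\perp$, and join it to the two end germs by a cutoff function of $x$. On the edge all these maps have the same tangential derivative, and the condition $H_x\wedge H_y>0$ is convex in $H_y$. Hence $H$ is regular near $X$.

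\step{5}{Filling the bad squares}
In each bad square $Q$ take a smooth convex domain $D_Q$ whose boundary lies in the interior of the collar. Choose a sense-preserving diffeomorphism $\iota_Q$ from a neighbourhood of $\overline\D$ onto a neighbourhood of $\overline D_Q$ with $\iota_Q(\D)=D_Q$. Let $\Theta$ be a smooth homeomorphism that is the identity outside the collars, fixes each $\partial D_Q$ pointwise, is regular off these curves, and satisfies $\partial_r(\Theta\circ\iota_Q)=0$ on $\partial\D$. We take all these objects to be scaled copies of fixed ones.

On $Q\setminus D_Q$ the smooth map $\Psi\circ\Theta$ takes values in $\partial Q$. Where its value lies in an edge $e$, we have $H\circ\Psi\circ\Theta=H|_e(w)$. Here $w$ is the coordinate of $\Psi\circ\Theta$ along $e$, and $|\nabla w|+|e||D^2w|\le C$ on $Q$. Apply \eqref{parts} with $h=|H''|^q$ on horizontal and vertical lines and on $\partial D_Q$. This gives
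\begin{multline}\label{collar}
\E(H\circ\Psi\circ\Theta,Q\setminus D_Q)+\max_Q\omega\cdot(\diam Q)^{2-2q}\|(H\circ\Psi\circ\iota_Q)''\|^q_{L^q(\partial\D)}\\
\le C\sum_{e\subset\partial Q}\E(F,e).
\end{multline}

Take $\Psi'$ so close to $\Psi$ that
$$
g_0=H\circ\Psi'\circ\Theta
$$
is defined outside the domains $D_Q$, that \eqref{collar} holds for $\Psi'$, and that $[g_0-H\circ\Psi\circ\Theta]\le\eps$ on this set. The map $H$ is an embedding near $\partial Q$. So for close $\Psi'$ the curve $g_0\circ\iota_Q|_{\partial\D}$ is a positively oriented smooth embedding. Extend it by Theorem \ref{ext} to a map $G_Q$, and put $g_0=G_Q\circ\iota_Q^{-1}$ in $D_Q$.

The radial derivatives vanish on both sides of $\partial D_Q$. Hence $g_0\in C^1\cap W^{2,q}_{\rm loc}$. It is regular off these curves, and its tangential derivative on them is nonzero. It maps the two sides of $\partial D_Q$ to the two sides of the image curve. Thus $g_0$ is a sense-preserving local homeomorphism with $Dg_0\ne0$ everywhere.

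\step{6}{Conclusion}
Outside $U$ we have $g_0=f_N$. Theorem \ref{ext}, \eqref{grid} and \eqref{collar} give $\E(g_0,U)\le C\eps$. By \eqref{bad}, $\E(g_0-f_N,\Omega)\le C\eps$.

It remains to estimate the values. On the good squares and at the vertices, $H\circ\Psi\circ\Theta=f_N\circ\tau_a\circ\Psi$. If $\tau_a\circ\Psi$ moves a point, then the point and its image lie in one ball $B^j$ of a bad square. Consequently
$$
\int_\Omega\omega\rho^{-2q}|g_0-f_N|^q\le C\eps+C\sum_{Q_j\text{ bad}}\omega(z_j)r_j^{2-2q}\bigl((\osc_{B^j}f_N)^q+(\osc_{Q_j}g_0)^q\bigr).
$$
By the Sobolev embedding each summand is at most $C\E(f_N,B^j)+C\E(g_0,Q_j)$. Hence $[g_0-f]_\Omega\le C\eps$.

For small $\eps$, Section \ref{fine} shows that $g_0$ is a homeomorphism of $\Omega$ onto $f(\Omega)$. Lemma \ref{soft} now provides a diffeomorphism $g$ onto $f(\Omega)$ with $[g-f]_\Omega\le C\eps$. Since $\rho\le1$ and $\omega$ was arbitrary, the theorem follows.
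\end{proof}

\end{document}
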